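\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\om}{\omega}
\newcommand{\wi}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\dist}{dist}
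\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Poincar\'e series and the algebraicity of finite-volume quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a discrete group acting on a Hermitian manifold of bounded geometry and on a uniformly positive line bundle over it. We prove that if the quotient has finite volume, then it is a quasi-projective variety, embedded by Poincar\'e series of a single weight. In large weight, the Poincar\'e series of the Bergman kernel vanish only when the stabilizer of their centre forces them to. Nothing is assumed about the topology of the quotient, the shape of its ends or the sign of its Ricci curvature. For free actions of arbitrary covolume, we prove that every irreducible closed analytic subset of finite volume in the quotient is quasi-projective.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

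Let $(\wi X,J,g)$ be a connected Hermitian manifold of complex dimension $n\geq1$. Let $L$ be a holomorphic Hermitian line bundle and $E$ a holomorphic Hermitian vector bundle on $\wi X$. Throughout the paper, these data have bounded geometry (Definition \ref{bg}), and for some $\varepsilon>0$ the Chern curvature of $L$ satisfies
\begin{equation}\label{pos}
\om(\cdot,J\cdot)\geq\varepsilon g\,,\qquad\text{where}\quad \om:=\frac{\sqrt{-1}}{2\pi}R^{L}\,.
\end{equation}
Let $\Gamma$ be a properly discontinuous group of holomorphic isometries of $\wi X$, whose action lifts to holomorphic Hermitian actions on $L$ and $E$. We write $\pi:\wi X\to X:=\wi X/\Gamma$ for the projection and $\Gamma_y$ for the stabilizer of $y\in\wi X$. Let $\wi P_p$ be the Bergman kernel of $L^p\otimes E$ on $\wi X$. For $p$ large and $\xi\in(L^p\otimes E)_y$, the \emph{Poincar\'e series} of weight $p$ and centre $y$ is the invariant holomorphic section
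\begin{equation}\label{theta}
\theta_{p,\xi}(x):=\sum_{\gamma\in\Gamma}\gamma^{-1}.\wi P_p(\gamma x,y)\,\xi\,.
\end{equation}

Ioos, Lu, Ma and Marinescu proved in \cite{ILMM} that this sum computes the Bergman kernel of $X$ when $X$ has finite volume. They deduced non-vanishing theorems in which the weight must exceed a threshold depending on a compact set containing the centre. Whether one weight works for all centres is tied to the problem for which Poincar\'e series were invented, that of realizing $X$ as an algebraic variety. Our main result settles both questions under the hypotheses of \cite{ILMM}.

\begin{theorem}\label{main}
If $X=\wi X/\Gamma$ has finite volume, then $X$ is a quasi-projective variety. Moreover, there exist $p_0,q\in\N^*$, with $q=1$ if $\Gamma$ acts freely, such that the following holds for all $p\geq p_0$.
\begin{itemize}
\item[(i)] The series $\theta_{p,\xi}$ span the space $H^0_{(2)}(X,L^p\otimes E)$ of square-integrable holomorphic sections over $X$, and this space is finite-dimensional.
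\item[(ii)] For every $y\in\wi X$ and every $\xi\in(L^p\otimes E)_y$, we have
\[
\theta_{p,\xi}\equiv0\quad\Longleftrightarrow\quad\sum_{\gamma\in\Gamma_y}\gamma.\xi=0\,.
\]
\item[(iii)] If $E=\C$ and $q$ divides $p$, then the series $\theta_{p,\xi}$ embed $X$ as a Zariski open subset of a projective variety of degree at most $p^n\int_X\om^n$.
\end{itemize}
\end{theorem}

For compact quotients of bounded domains, the embedding by Poincar\'e series is a theorem of Cartan \cite{Car57}. For arithmetic quotients of bounded symmetric domains, quasi-projectivity is the theorem of Baily and Borel \cite{BB66}, which rests on reduction theory. Siu and Yau \cite{SY82}, Nadel and Tsuji \cite{NT88}, and Marinescu and Dinh \cite{MD06} obtained compactification theorems from the pseudoconcavity of the ends.

The closest earlier result is due to Mok and Zhong \cite{MZ89}. They showed that a complete K\"ahler manifold of finite volume, bounded curvature and negative Ricci curvature is quasi-projective, provided it has \emph{finite topological type}; see also Yeung \cite{Yeu91}, and \cite[Corollary 2]{Yeu09} for quotients of uniformly squeezing domains. The topological hypothesis serves to remove the base points in finitely many steps. In Theorem \ref{main} the line bundle is unrelated to the canonical bundle, and finite topological type is part of the conclusion.

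Yau asked in \cite{Yau82} whether complete K\"ahler manifolds of finite volume and bounded curvature are Zariski open in projective manifolds. We obtain an affirmative answer for Hodge metrics whose universal covering does not collapse.

\begin{corollary}\label{hodge}
Let $(M,\om_M)$ be a connected complete K\"ahler manifold of finite volume and bounded sectional curvature, whose K\"ahler class is integral. If the universal covering of $M$ has positive injectivity radius, then $M$ is quasi-projective.
\end{corollary}

Another consequence is that the group $\Gamma$ in Theorem \ref{main} is always finitely generated (Proposition \ref{group}). The Riemannian analogue is false: Gromov \cite{Gro78} constructed complete manifolds of finite volume and bounded non-positive curvature whose fundamental group is not finitely generated.

Our method also applies to subvarieties, which may be singular and have unbounded intrinsic curvature, inside quotients which may have infinite volume and need not be algebraic.

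\begin{theorem}\label{sub}
Suppose that $\Gamma$ acts freely, with no assumption on the volume of $X$, and take $E=\C$. Let $Z\subset X$ be an irreducible closed analytic subset of dimension $d\geq1$ with $\int_Z\om^d<+\infty$. Then for all large $p$, the restrictions to $Z$ of the series $\theta_{p,\xi}$ span a finite-dimensional space, which embeds $Z$ as a Zariski open subset of a projective variety of degree at most $p^d\int_Z\om^d$.
\end{theorem}

The proof has two parts. In the first, we show that the complement of the zero set of a suitable Poincar\'e series is an affine variety. The ingredients are Siegel's dimension count, a B\'ezout estimate and $L^2$ estimates for $\db$, and the idea of combining them comes from \cite{Mok84,Dem85,MZ89}.

The second part shows that finitely many sections suffice to remove all base points (Theorem \ref{finite}). This is the main new step. We compactify one affine chart and consider the local monodromy of the covering $\pi$ along the boundary. On a well-chosen compactification, every point missing from the chart lies over a boundary point with finite local monodromy. Because $\wi X$ does not collapse, a neighbourhood of such a boundary point lifts to a bounded subset of $\wi X$. The Noetherian property of the Zariski topology then gives the result. The model for this use of monodromy is Griffiths' proper extension of period maps \cite[\S\,9]{Gri70}.

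Section \ref{s1} collects the known results that we need. Section \ref{s2} studies Poincar\'e series for groups of arbitrary covolume. The affine charts are constructed in Section \ref{s3}, and the monodromy argument occupies Section \ref{s4}. Theorems \ref{main} and \ref{sub} are proved in Section \ref{s5}. Section \ref{s6} contains the proof of Corollary \ref{hodge} and some examples.

\section{Setting}\label{s1}

\begin{definition}\label{bg}
The manifold $(\wi X,J,g)$ has \emph{bounded geometry} if it is complete, its injectivity radius is positive, and $J$ and the Riemann tensor are bounded together with all their covariant derivatives. A holomorphic Hermitian bundle has bounded geometry if its Chern curvature is bounded together with all its covariant derivatives. We call it \emph{admissible} if it also carries a holomorphic Hermitian lift of the action of $\Gamma$.
\end{definition}

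The canonical bundle $K_{\wi X}$ is admissible, and so are duals, tensor products and exterior powers of admissible bundles. From now on $E$ denotes any admissible bundle. By \eqref{pos}, $\om$ is a K\"ahler metric of bounded geometry, uniformly equivalent to $g$.

We use two standard consequences of bounded geometry. First, by interior elliptic estimates, a bounded holomorphic section of an admissible bundle has bounded covariant derivative. Second, each $x\in\wi X$ is the centre of a holomorphic chart, defined on the unit ball of $\C^n$ and with image in the geodesic ball $B(x,1)$, in which $\om$ is equivalent to the Euclidean metric with constants independent of $x$ (see \cite[Theorem 9]{WY20}). We refer to these as \emph{uniform charts}.

\begin{theorem}[{\cite[Theorem 1]{MM15}}]\label{decay}
There exists $\mathbf c>0$ such that for all large $p$, all $k\in\N$ and all $x,y\in\wi X$,
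\[
|\wi P_p(x,y)|_{\cC^k}\leq C_k\,p^{n+k/2}\exp\big(-\mathbf c\sqrt p\,\dist(x,y)\big)\,.
\]
\end{theorem}

By Bishop's volume comparison and \cite[Lemma 2.1]{ILMM}, there exists $\kappa>0$ such that for all $x,y\in\wi X$ and $r>0$,
\begin{equation}\label{count}
\Vol B(x,r)\leq Ce^{\kappa r}\,,\qquad\#\{\gamma\in\Gamma:\dist(\gamma x,y)\leq r\}\leq C_y\,e^{\kappa r}\,.
\end{equation}
It is essential that $C_y$ does not depend on $x$. It follows that for all $a,\delta\geq0$,
\begin{equation}\label{tail}
\sum_{\gamma\,:\,\dist(\gamma x,y)\geq\delta}e^{-(\kappa+1+a)\dist(\gamma x,y)}\leq C'_y\,e^{-a\delta}\,.
\end{equation}
The next result is needed only for Theorem \ref{main}\,(i).

\begin{theorem}[{\cite[Theorem 2.2]{ILMM}}]\label{ilmm}
If $X$ has finite volume and $p$ is large, then $\sum_\gamma\gamma^{-1}.\wi P_p(\gamma x,y)$ is the reproducing kernel of $H^0_{(2)}(X,L^p\otimes E)$.
\end{theorem}

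Besides Hironaka's resolution of singularities and the H\"ormander--Demailly $L^2$ estimates \cite{Dem82}, we use the following classical facts.
\begin{itemize}
\item \emph{Lelong's inequality.} An effective analytic cycle of pure dimension $k$ in a Euclidean ball of radius $r$ has volume at least $\pi^kr^{2k}/k!$ times its multiplicity at the centre.
\item \emph{Bishop's theorem} \cite{Bis64}. Let $A$ be a closed analytic subset of a Hermitian manifold $M$. If $G\subset M\setminus A$ is a closed analytic subset of pure dimension and finite volume, then its closure is analytic in $M$.
\item \emph{Serre's criterion} \cite[Proposition 8]{Ser56}. A holomorphic function on an algebraic variety is regular if its graph is algebraic. In particular, a rational function which is holomorphic is regular.
\end{itemize}
We set $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$, and $\om_{FS}$ is the Fubini--Study form of degree one.

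\section{Poincar\'e series on covering manifolds}\label{s2}

In this section the volume of $X$ is arbitrary. For $p\geq1$, let $\cA_p(E)$ be the space of bounded $\Gamma$-invariant holomorphic sections of $L^p\otimes E$. Fix $o\in\wi X$, and let $\cE_p(E)$ be the space of holomorphic sections $f$ of $L^p\otimes E$ on $\wi X$ such that
\[
|f(x)|=O\big(e^{-(\kappa+2)\dist(x,o)}\big)\,.
\]
By \eqref{count}, these sections are integrable and square-integrable. Set
\[
\Theta f(x):=\sum_{\gamma\in\Gamma}\gamma^{-1}.f(\gamma x)\,,\qquad\cS_p(E):=\Theta\,\cE_p(E)\,.
\]
We omit $E$ from the notation when $E=\C$. By \eqref{tail}, we have $|\Theta f(x)|\leq Ce^{-\dist(\Gamma x,o)}$. Hence $\cS_p(E)\subset\cA_p(E)$, and
\begin{equation}\label{proper}
\{|s|\geq c\}\subset X\ \text{ is compact for all $s\in\cS_p(E)$ and $c>0$.}
\end{equation}
Since $t\,\Theta f=\Theta(tf)$ for $t\in\cA_{p'}$, we also have
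\begin{equation}\label{ideal}
\cA_{p'}\cdot\cS_p(E)\subset\cS_{p+p'}(E)\,.
\end{equation}
By Theorem \ref{decay}, all the series $\theta_{p,\xi}$ belong to $\cS_p(E)$ once $p$ is large.

\begin{lemma}\label{span}
For all large $p$, the following holds.
\begin{itemize}
\item[(a)] If $\xi\in(L^p\otimes E)_y$ and $\theta_{p,\xi}\equiv0$, then $\xi$ is orthogonal to $s(y)$ for all $s\in\cS_p(E)$.
\item[(b)] If the space $\cS_p(E)|_Z$ of restrictions to a subset $Z\subset X$ is finite-dimensional, then it is spanned by the restrictions of the series $\theta_{p,\xi}$.
\end{itemize}
\end{lemma}

\begin{proof}
By invariance of the Bergman kernel,
\begin{equation}\label{theta2}
\theta_{p,\xi}=\sum_{\gamma\in\Gamma}\wi P_p(\cdot,\gamma y)\,\gamma.\xi\,,
\end{equation}
and the sum of the norms of the terms is bounded on $\wi X$ by \eqref{tail}. The reproducing property, Fubini's theorem and the symmetry of $\wi P_p$ give
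\begin{equation}\label{dual}
\langle\Theta f(y),\xi\rangle=\int_{\wi X}\langle f,\theta_{p,\xi}\rangle\,dv_{\wi X}\,,\qquad
\langle\theta_{p,\eta}(y),\xi\rangle=\langle\eta,\theta_{p,\xi}(x)\rangle\,,
\end{equation}
for $f\in\cE_p(E)$ and $\eta\in(L^p\otimes E)_x$. The first identity proves (a).

In (b), every linear form on $\cS_p(E)|_Z$ is a finite sum $s\mapsto\sum_i\langle s(y_i),\xi_i\rangle$. If it annihilates all the series $\theta_{p,\eta}$, then $\sum_i\theta_{p,\xi_i}\equiv0$ by the second identity. The form is then zero by the first.
\end{proof}

The next lemma is the analogue in our setting of Cartan's interpolation lemma \cite{Car57}.

\begin{lemma}\label{jets}
Let $x,x'\in\wi X$ have distinct orbits. For all $p$ large enough, depending on $x$, $x'$ and $E$, every pair consisting of a $\Gamma_x$-invariant $1$-jet at $x$ and a $\Gamma_{x'}$-invariant $1$-jet at $x'$ is realized by a section in $\cS_p(E)$.
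\end{lemma}

\begin{proof}
Let $j$ be the map $s\mapsto(s(x),\nabla s(x))$ from $H^0_{(2)}(\wi X,L^p\otimes E)$ to the Hermitian space of $1$-jets at $x$. We first check that $j$ has a right inverse bounded uniformly in large $p$.

Choose coordinates $z$ centred at $x$, a holomorphic frame of $E$, and a holomorphic frame $e$ of $L$ with $|e(x)|=1$ and $|e|\leq1$, so that $\nabla e(x)=0$. Let $\chi$ be a cut-off function equal to $1$ near $x$, and let $Q$ be a local section of $E$ with affine coefficients. On the complete K\"ahler manifold $(\wi X,\om)$, solve $\db u=\db\chi\otimes Q\,e^p$ with the additional weight $(2n+2)\chi\log|z|$. For $p$ large, the $L^2$ estimate gives $\|u\|_{L^2}\leq C|Q|$, and the weight forces $ju=0$. Thus $\chi Qe^p-u$ is holomorphic, has the same $1$-jet as $Qe^p$, and has norm at most $C'|Q|$.

It follows that $(jj^*)^{-1}$ is bounded uniformly in $p$. For a jet $\eta$, the section $f_\eta:=j^*(jj^*)^{-1}\eta$ has jet $\eta$ at $x$. It is a combination, with coefficients $O(|\eta|)$, of $\wi P_p(\cdot,x)$ and its first derivatives in the second variable. By Theorem \ref{decay},
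\[
|f_\eta|_{\cC^1}\leq Cp^{n+1}e^{-\mathbf c\sqrt p\,\dist(\cdot,x)}|\eta|\,.
\]
Let $\eta$ be $\Gamma_x$-invariant. The point $x$ is at positive distance from $\Gamma x'$ and from $\Gamma x\setminus\{x\}$. So by \eqref{tail}, the $1$-jet of $\Theta f_\eta$ is $\#\Gamma_x\cdot\eta+o(|\eta|)$ at $x$ and $o(|\eta|)$ at $x'$, as $p\to+\infty$. The same holds with $x$ and $x'$ exchanged, and the lemma follows.
\end{proof}

\begin{lemma}\label{dom}
Let $t\in\cA_p(E)$ and let $x\in\wi X$ satisfy $t(x)\neq0$. Then there exist $\ell\geq1$ and $\sigma\in\cS_\ell$ with $\sigma(x)\neq0$ and $|\sigma|\leq C|t|$ on $\wi X$.
\end{lemma}

\begin{proof}
Let $E'=(L^p\otimes E)^*$, and let $\ell$ be a large multiple of $\#\Gamma_x$. Since $t(x)$ is $\Gamma_x$-invariant, Lemma \ref{jets} gives $f\in\cE_\ell(E')$ such that the contraction $\sigma=(\Theta f,t)=\Theta(f,t)$ does not vanish at $x$.
\end{proof}

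\section{Subvarieties of finite volume}\label{s3}

In Sections \ref{s3} to \ref{s5}, we fix an irreducible closed analytic subset $Z\subset X$ of dimension $d\geq1$ such that
\begin{equation}\label{standing}
\int_Z\om^d<+\infty\,,\qquad\text{and either $Z=X$ or $\Gamma$ acts freely.}
\end{equation}
For $s\in\cA_p$, we write $X_s$ and $Z_s$ for the subsets of $X$ and $Z$ where $s\neq0$. For a finite family $V=(s_0,\dots,s_M)$ in $\cA_p$, we set $|V|^2=\sum_i|s_i|^2$ and $\Phi_V=[s_0:\dots:s_M]$.

\begin{lemma}\label{bezout}
We have $\dim\cA_p|_Z=O(p^d)$. If a finite family $V\subset\cA_p$ does not vanish identically on $Z$, then the Zariski closure of $\Phi_V(Z\cap\{|V|>0\})$ is irreducible of dimension at most $d$, and
\begin{equation}\label{mass}
\int_{Z\cap\{|V|>0\}}(\Phi_V^*\om_{FS})^k\wedge\om^{d-k}\leq p^k\int_Z\om^d\qquad\text{for }0\leq k\leq d\,.
\end{equation}
\end{lemma}

\begin{proof}
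Let $\eta$ be a smooth invariant $(2d-1)$-form on $\wi X$ with $\eta$ and $d\eta$ bounded. Then $\int_Zd\eta=0$. This follows from Stokes' theorem on the analytic set or orbifold $Z$, because its volume is finite and completeness provides an exhausting sequence of cut-off functions on $X$ whose differentials tend uniformly to zero.

For $\delta>0$, set $u_\delta=\log(\delta+|V|^2)$ and $\om_\delta=p\,\om+dd^cu_\delta$. The forms $d^cu_\delta$ and $\om_\delta$ are bounded, since the sections $s_i$ and $\nabla s_i$ are. In a local holomorphic frame we have $|s_i|^2=|f_i|^2e^{-p\varphi}$ with $\om=dd^c\varphi$, so that
\[
\om_\delta=dd^c\log\Big(\delta e^{p\varphi}+\sum_i|f_i|^2\Big)\geq0\,.
\]
By the previous paragraph,
\begin{equation}\label{stokes}
\int_Z\om_\delta^k\wedge\om^{d-k}=p^k\int_Z\om^d\,.
\end{equation}
Letting $\delta\to0$ gives \eqref{mass} by Fatou's lemma.

Now let $V$ consist of one section $s$ with $s|_Z\not\equiv0$, and fix a smooth point $z\in Z$ with trivial stabilizer. On $Z$ near $z$, the forms $\om_\delta$ converge weakly to the divisor of $s$. By \eqref{stokes} with $k=1$ and Lelong's inequality, $s|_Z$ vanishes at $z$ to order at most $Cp$, with $C$ independent of $s$ and $p$. Hence $\dim\cA_p|_Z=O(p^d)$.

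Finally, the homogeneous coordinate ring of the Zariski closure in the statement is a graded subring of $\C\oplus\bigoplus_{k\geq1}\cA_{kp}|_Z$. So it is a domain with Hilbert function $O(k^d)$.
\end{proof}

The next proposition concerns the ambient space only. Its purpose is to produce functions on $X_\sigma$ which become large where $\sigma$ is small.

\begin{proposition}\label{peak}
Set $m=4n+5$, and let $x\in X$ have trivial stabilizer. There exist $\ell\geq1$, $\sigma\in\cS_\ell$ and $C>0$ such that $x\in X_\sigma$, all points of $X_\sigma$ have trivial stabilizer, and the following holds.
\begin{itemize}
\item[(a)] The functions $t/\sigma^m$, for $t\in\cA_{m\ell}$, separate the points of $X_\sigma$ and give local coordinates at each of them.
\item[(b)] For each $y\in X_\sigma$, there exists $t_y\in\cA_{m\ell}$ with $(t_y/\sigma^m)(y)=1$ and $\sup_X|t_y|\leq C|\sigma(y)|$.
\end{itemize}
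\end{proposition}

\begin{proof}
By Lemma \ref{jets}, there are $s_0,\dots,s_n\in\cA_p$, for some $p$, whose $1$-jets at $x$ form a basis, with $s_0(x)\neq0$. The determinant $\tau$ of their $1$-jets belongs to $\cA_{(n+1)p}(K_{\wi X})$. Apply Lemma \ref{dom} to $s_0\tau$ and rescale. We get $\sigma\in\cS_\ell$ with $\sigma(x)\neq0$ such that $w:=|\sigma|$ satisfies
\[
w\leq1\,,\qquad w\leq C|s_0|\,,\qquad w\leq C|\tau|\,.
\]
On $\{\sigma\neq0\}$, consider the invariant map $F=(s_1/s_0,\dots,s_n/s_0)$. For every tangent vector $v$ we have
\begin{equation}\label{Fbounds}
|F|\leq Cw^{-1}\,,\qquad|v|\leq Cw^{-1}|dF(v)|\,.
\end{equation}
To see the second inequality, note that the matrix of $1$-jets is bounded, so its inverse has norm at most $C/w$. Hence there is a combination $s=\sum_ia_is_i$ with $|a|\leq C/w$ which vanishes at the base point of $v$ and satisfies $|\nabla_vs|=|v|$. It remains to observe that $\nabla_vs=s_0\sum_{i\geq1}a_i\,dF_i(v)$.

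So $F$ is a local biholomorphism. As it is invariant, stabilizers are trivial on $\{\sigma\neq0\}$. The manifold $X_\sigma$ is Stein, because $-\log w$ is a strictly plurisubharmonic exhaustion by \eqref{proper}.

Since $\nabla\sigma$ is bounded, \eqref{Fbounds} gives $|d(w^2)(v)|\leq C|dF(v)|$. Let $y\in X_\sigma$ and $r(y)=c\,w(y)^2$, where $c>0$ is a small constant. Along the lift starting at $y$ of a segment of length at most $r(y)$, we then have
\begin{equation}\label{comparable}
w(y)/2\leq w\leq2w(y)\,.
\end{equation}
By \eqref{proper}, such a lift stays in a compact subset of $X_\sigma$, so the whole segment lifts. Thus $F$ maps a neighbourhood $B_y$ of $y$ biholomorphically onto the ball of centre $F(y)$ and radius $r(y)$, and \eqref{comparable} holds on $B_y$.

Equip $X_\sigma$ with the pull-back by $F$ of the Euclidean metric and of the Lebesgue measure $d\lambda$. Let $\chi$ be a cut-off function with compact support in $B_y$, equal to $1$ on the concentric ball of half the radius, with $|d\chi|\leq C/r(y)$. The function
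\[
\varphi=-(2n+6)\log w+2n\log|F-F(y)|
\]
is plurisubharmonic. The $L^2$ estimate on the Stein manifold $X_\sigma$, with weight $\varphi+2\log(1+|F|^2)$, gives a solution of $\db u=\db\chi$ such that
\[
\int_{X_\sigma}\frac{|u|^2e^{-\varphi}}{(1+|F|^2)^{2}}\,d\lambda\leq C\int_{X_\sigma}|\db\chi|^2e^{-\varphi}\,d\lambda\leq C\,\frac{w(y)^{2n+6}}{r(y)^2}\leq C\,w(y)^{2n+2}\,.
\]
Here and below the constants do not depend on $y$. The singularity of $\varphi$ forces $u$ to vanish on the fibre $F^{-1}(F(y))$. So the holomorphic function $h=\chi-u$ equals $1$ at $y$ and vanishes at the other points of this fibre.

By \eqref{Fbounds}, we have $|F-F(y)|\leq C\,(w\,w(y))^{-1}$ and $1+|F|^2\leq Cw^{-2}$. Therefore
\[
\int_{X_\sigma}|h|^2\,w^{4n+10}\,d\lambda\leq C\,w(y)^2\,.
\]
For any $y'\in X_\sigma$, apply the mean value inequality on $B_{y'}$, whose measure is a constant times $w(y')^{4n}$. We get $|h(y')|\,w(y')^{4n+5}\leq C\,w(y)$. So the section $t_y=h\sigma^m$ is bounded by $Cw(y)$, and it extends to an element of $\cA_{m\ell}$ by Riemann's theorem. This proves (b).

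In the same way, $F_i\sigma^m\in\cA_{m\ell}$ by \eqref{Fbounds}. The functions $F_i$ are local coordinates, and the functions $h$ separate the points in each fibre of $F$. This proves (a).
\end{proof}

\begin{proposition}\label{affine}
Let $\sigma$ be given by Proposition \ref{peak} for a point $x\in Z$. Let $t_1,\dots,t_M\in\cA_{m\ell}$ restrict to a basis of $\cA_{m\ell}|_Z$. Then $\Psi=(t_i/\sigma^m)_i$ maps $Z_\sigma$ biholomorphically onto a closed algebraic subvariety of $\C^M$. For this algebraic structure and for all $s,t\in\cA_p$, the set $Z_\sigma\cap Z_s$ is Zariski open and $t/s$ is regular on it.
\end{proposition}

\begin{proof}
By Proposition \ref{peak}\,(a), $\Psi$ is injective and is a local embedding. For $y\in Z_\sigma$, write $t_y|_Z=\sum_ia_it_i|_Z$. All norms on $\cA_{m\ell}|_Z$ are equivalent, so $|a|\leq C|\sigma(y)|$. Since $\sum_ia_i\Psi_i(y)=1$, we get $|\Psi(y)|\geq C^{-1}|\sigma(y)|^{-1}$. By \eqref{proper}, $\Psi$ is proper.

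Thus $\Psi$ is a closed embedding. Its image is a closed analytic set of dimension $d$, contained by Lemma \ref{bezout} in an irreducible affine variety of dimension at most $d$. Such a variety is analytically irreducible, so it equals the image.

For $t\in\cA_{j\ell}$, the same argument applies to the closed embedding $(\Psi,t/\sigma^j)$. Hence $t/\sigma^j$ has algebraic graph and is regular. For $s,t\in\cA_p$, we conclude by writing $t/s$ as the quotient of $ts^{\ell-1}/\sigma^p$ by $s^\ell/\sigma^p$.
\end{proof}

\section{Monodromy at infinity}\label{s4}

Fix one affine chart $Z_\sigma$ as in Proposition \ref{affine}, and let $U$ be its smooth locus. The complement $Z\setminus U$ is a nowhere dense analytic subset, which a priori could have infinitely many irreducible components. The goal of this section is the following finiteness theorem.

\begin{theorem}\label{finite}
Every subset of $\bigcup_{p\geq1}\cA_p$ with no common zero on $Z$ has a finite subset with no common zero on $Z$.
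\end{theorem}

Let $Y$ be a smooth projective compactification of $U$ such that $D=Y\setminus U$ is a divisor with simple normal crossings. Every rational function on $Y$ is a quotient of two sections in some $\cA_p$. Clearing denominators, we find a finite family $V_Y\subset\cA_p$ such that a projective embedding of $Y$ agrees with $\Phi_{V_Y}$ on the dense open subset $U\cap\{|V_Y|>0\}$. By \eqref{mass}, the induced K\"ahler form $\beta$ on $Y$ satisfies
\begin{equation}\label{graphvol}
\int_U(\beta+\om)^d<+\infty\,.
\end{equation}

The map $\pi^{-1}(U)\to U$ is a principal $\Gamma$-covering. Let $y\in Y$ lie on exactly $r\geq0$ components of $D$, and let $N$ be a small coordinate polydisc centred at $y$. The meridians identify $\pi_1(N\cap U)$ with $\Z^r$. We denote by $\Lambda_y\subset\Z^r$ the subgroup of loops whose lifts to $\wi X$ are closed.

\begin{lemma}\label{model}
One can choose $Y$ so that for every $y\in Y$, if $\Lambda_y$ contains a vector with all coordinates positive, then $\Lambda_y$ has finite index in $\Z^r$.
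\end{lemma}

\begin{proof}
Start from any compactification $Y_0$ with simple normal crossing boundary. Cover it by finitely many coordinate polydiscs $N$, in each of which the boundary components $D_1,\dots,D_k$ meeting $N$ are given by $z_1=0,\dots,z_k=0$. Let $\Lambda_N\subset\Z^k=\pi_1(N\cap U)$ be the subgroup of loops with closed lifts. Choose finitely many vectors $a\in\Z^k$ spanning the annihilator of $\Lambda_N$. Write each of them as $a=a^+-a^-$ with $a^\pm\in\N^k$, and consider on $Y_0$ the ideal sheaf
\[
\cO\Big(-\sum_ia_i^+D_i\Big)+\cO\Big(-\sum_ia_i^-D_i\Big)\,.
\]
These finitely many ideals are trivial on $U$. Let $Y\to Y_0$ be a projective resolution which makes them all invertible, is an isomorphism over $U$, and has simple normal crossing boundary.

Let $y\in Y$ lie over $N$. The $j$-th meridian at $y$ has image $v_j\in\Z^k$, the vector of vanishing orders of $z_1,\dots,z_k$ along the $j$-th component of $D$ through $y$. Moreover, $\Lambda_y$ is the preimage of $\Lambda_N$.

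For each $a$, the ideal $(z^{a^+},z^{a^-})$ is principal in the local ring at $y$, so it is generated by one of the two monomials. Hence $z^a$ or $z^{-a}$ is holomorphic at $y$. The integers $\langle a,v_j\rangle$, for $1\leq j\leq r$, are therefore all non-negative or all non-positive.

Suppose that $(c_1,\dots,c_r)\in\Lambda_y$ with all $c_j>0$. Then $\sum_jc_j\langle a,v_j\rangle=0$, so $\langle a,v_j\rangle=0$ for all $a$ and $j$. Thus each $v_j$ lies in $\Lambda_N\otimes\Q$, and $\Lambda_y$ contains a non-zero multiple of each meridian.
\end{proof}

We fix $Y$ as in Lemma \ref{model}. We say that $y\in Y$ is \emph{at finite distance} if it has a neighbourhood $N$ such that $N\cap U$ is relatively compact in $Z$.

\begin{lemma}\label{bounded}
If $\Lambda_y$ has finite index, then $y$ is at finite distance.
\end{lemma}

\begin{proof}
Let $N$ be a small polydisc centred at $y$, and let $G$ be a connected component of
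\[
\{(u,x)\in(N\cap U)\times\wi X:\pi(x)=u\}\,.
\]
It is a closed submanifold of $(N\setminus D)\times\wi X$, and it is a covering of $N\cap U$ of finite degree $[\Z^r:\Lambda_y]$. By \eqref{graphvol}, it has finite volume for the product metric $\beta+\om$. By Bishop's theorem, its closure $\ov G$ is an analytic subset of $N\times\wi X$ of pure dimension $d$, with the same volume.

Let $N'\Subset N$ be a smaller neighbourhood of $y$. Apply Lelong's inequality to $\ov G$ in the product of $N$ with a uniform chart. We get $c>0$ such that
\[
\Vol\big(\ov G\cap(N\times B(x,1))\big)\geq c\qquad\text{for all }(u,x)\in G\text{ with }u\in N'\,.
\]
The set of such points $x$ therefore contains no infinite subset with mutual distances at least $2$. So it is bounded in $\wi X$, and its image $N'\cap U$ is relatively compact in $X$, hence in $Z$.
\end{proof}

\begin{proposition}\label{reach}
For every $z\in Z$, there is a sequence in $U$ which converges to $z$ in $Z$ and converges in $Y$ to a point at finite distance.
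\end{proposition}

\begin{proof}
The set $A=(Z\setminus U)\cup(Z\cap\{|V_Y|=0\})$ is analytic and nowhere dense in $Z$. By the curve selection lemma, there is a holomorphic map $\wi c:\Delta\to\pi^{-1}(Z)$ from the unit disc such that $c=\pi\circ\wi c$ satisfies $c(0)=z$ and $c(\Delta^*)\cap A=\emptyset$.

The homogeneous coordinates of $c:\Delta^*\to Y$ are the sections of $V_Y$ composed with $\wi c$, and these are holomorphic on $\Delta$. So this map extends holomorphically to $\Delta$. Let $y\in Y$ be its value at $0$.

The class in $\Z^r$ of the image of a small circle is the vector of intersection multiplicities of this disc with the components of $D$ through $y$. All its coordinates are positive. It belongs to $\Lambda_y$, because $\wi c$ lifts the circle to a closed loop. By Lemmas \ref{model} and \ref{bounded}, $y$ is at finite distance.
\end{proof}

To pass from compactness to the Zariski topology, we use a Thullen-type property of plurisubharmonic functions.

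\begin{lemma}\label{psh}
Let $D'$ be a simple normal crossing divisor in a complex manifold $Y'$ of dimension $d$, and let $\psi$ be a continuous plurisubharmonic function on $Y'\setminus D'$. The set of points of $Y'$ near which $\psi$ is not bounded above is a union of irreducible components of $D'$.
\end{lemma}

\begin{proof}
Consider first a chart in which $Y'\setminus D'$ is $\Delta^*\times\Delta^{d-1}$. The function
\[
M(t)=\max\{\psi(z):|z_1|=e^{t_1},\ |z_j|\leq e^{t_j}\text{ for }j\geq2\}
\]
is convex on $]-\infty,0[^{\,d}$. If $\psi$ is bounded above near the origin, then $M$ is bounded above on some half-line of direction $(-1,0,\dots,0)$. By convexity, it is bounded above on every such half-line. So $\psi$ is bounded above near every point of $\{0\}\times\Delta^{d-1}$. Using automorphisms of $\Delta^{d-1}$, we may replace the origin by any other point of this set.

The smooth points of $D'$ on a given component form a connected dense subset of it. So either $\psi$ is bounded above near all of them, or it is unbounded above near every point of the component. Finally, consider a point lying only on components of the first kind. The maximum principle, applied in each variable in turn, bounds $\psi$ near this point by its maximum on the distinguished boundary of a small polydisc.
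\end{proof}

Let $V\subset\cA_p$ be a finite family, no member of which vanishes identically on $Z$. We set
\[
Y_V:=\big\{y\in Y:\ \inf\nolimits_{N\cap U}|V|>0\ \text{ for some neighbourhood $N$ of $y$}\big\}\,.
\]
By Proposition \ref{affine}, the set $U'=U\cap\bigcap_{s\in V}Z_s$ is Zariski open in $U$, and $\Phi_V$ is regular on it. Choose a smooth projective compactification $Y'$ of $U'$ with simple normal crossing boundary, such that $\Phi_V$ and the inclusion $U'\subset Y$ extend to morphisms on $Y'$. Denote the latter morphism by $\mu:Y'\to Y$. Define $Y'_V\subset Y'$ in the same way as $Y_V$, with $U'$ in place of $U$.

\begin{lemma}\label{zariski}
The sets $Y'_V$ and $Y_V$ are Zariski open. Near each point of $Y'_V$, the norm of some $s\in V$ has a positive lower bound on $U'$.
\end{lemma}

\begin{proof}
Since $\Phi_V$ is a morphism on $Y'$, near each point of $Y'$ we have $|V|\leq C|s|$ for some $s\in V$. This gives the last assertion. It also shows that $Y'_V$ is the union over $s\in V$ of the sets where the plurisubharmonic function $-\log|s|$ is locally bounded above. So $Y'_V$ is Zariski open by Lemma \ref{psh}. As $\mu$ is proper and $U'$ is dense in $U$, we have $Y_V=Y\setminus\mu(Y'\setminus Y'_V)$, which is Zariski open as well.
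\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Discard the sections which vanish identically on $Z$. Each non-empty finite subset of the given set yields a family $V$, by raising its members to powers of a common weight. The Zariski open set $Y_V$ does not depend on this weight, and it increases with the finite subset. Since $Y$ is Noetherian, one of these sets, say $Y_{V_0}$, contains all the others.

Let $z\in Z$. By Proposition \ref{reach}, there are points $u_k\in U$ converging to $z$ in $Z$ and to some $y$ in $Y$, where $y$ has a neighbourhood $N$ with $N\cap U$ relatively compact in $Z$. Finitely many of the given sections have no common zero on the compact closure of $N\cap U$. So $y\in Y_V$ for some $V$, and hence $y\in Y_{V_0}$. It follows that $|V_0|(z)=\lim_k|V_0|(u_k)>0$.
\end{proof}

\section{Projective embeddings and non-vanishing}\label{s5}

\begin{proposition}\label{embed}
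There exist $p_1\geq1$ and a finite family $V_1\subset\cA_{p_1}$ with no common zero on $Z$, such that $\Phi_{V_1}$ maps $Z$ biholomorphically onto a Zariski open subset of a projective variety.
\end{proposition}

\begin{proof}
Suppose first that $\Gamma$ acts freely. Every point of $Z$ lies in an affine chart given by Proposition \ref{affine}. By Theorem \ref{finite}, finitely many such charts $Z_{\sigma_i}$, with $\sigma_i\in\cS_{\ell_i}$, cover $Z$. Let $p_1$ be a common multiple of the integers $m\ell_i$, and let $V_1$ restrict to a basis of $\cA_{p_1}|_Z$.

The section $\sigma_i^{p_1/\ell_i}$ defines a hyperplane $H_i$, and the preimage under $\Phi_{V_1}$ of the complement of $H_i$ is exactly $Z_{\sigma_i}$. By Proposition \ref{affine}, $\Phi_{V_1}$ embeds $Z_{\sigma_i}$ as a closed algebraic subvariety of this affine space. So it embeds $Z$ as a closed algebraic subvariety of the complement of $\bigcap_iH_i$.

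Suppose now that $Z=X$, and allow non-trivial stabilizers. By Lemma \ref{jets}, the sections in $\bigcup_p\cS_p$ have no common zero. By Theorem \ref{finite} and \eqref{ideal}, some finite family $V\subset\cS_q$ of non-zero sections has no common zero. Let $U'$, $Y'$ and $Y'_V$ be as in Lemma \ref{zariski}. For $j\geq1$, let $\Phi_j$ be the holomorphic map on $X$ defined by a basis of $\cA_{jq}$. By Lemma \ref{jets}, any two points of $X$ are separated by some $\Phi_j$. Multiplying by members of $V$, we see that two points separated by $\Phi_j$ are also separated by $\Phi_{j+1}$.

Near a point $y\in Y'_V$, some $s\in V$ satisfies $|s|\geq c>0$ on $U'$. The rational functions $t/s^j$, for $t\in\cA_{jq}$, are then bounded near $y$, hence regular at $y$. So $\Phi_j|_{U'}$ extends to a morphism $\Phi'_j$ on $Y'_V$. By \eqref{proper}, the inclusion $U'\to X$ has a cluster value $x$ at $y$. It satisfies $\Phi_j(x)=\Phi'_j(y)$ for all $j$, so it is unique. This defines a map
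\[
\iota:Y'_V\to X\qquad\text{with}\qquad\Phi'_j=\Phi_j\circ\iota\quad\text{for all }j\,.
\]

The map $\iota$ is surjective. Indeed, given $z\in X$, we can perturb the sequence of Proposition \ref{reach} so that it lies in $U'$. Its limit in $Y$ belongs to $Y_V$, since $V$ has no common zero. A subsequence then converges in $Y'$ to a point of $\mu^{-1}(Y_V)\subset Y'_V$, whose image under $\iota$ is $z$.

The sets $\{(y,y'):\Phi'_j(y)=\Phi'_j(y')\}$ form a decreasing sequence of Zariski closed subsets of $Y'_V\times Y'_V$, with intersection $\{\iota(y)=\iota(y')\}$. The sequence is stationary, so $\Phi_j$ is injective on $X$ for some $j$.

Let $R$ be the graded algebra generated by $\cA_{jq}$, placed in degree one, and let $\ov R$ be its normalization. A homogeneous element of $\ov R$ of degree $k\geq1$ is an invariant meromorphic section of $L^{kjq}$ which satisfies a homogeneous monic equation with bounded coefficients. So it is bounded, and it belongs to $\cA_{kjq}$.

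For suitable $k$, a basis $V_1$ of $\ov R_k$ embeds the normal projective variety $\ov X=\operatorname{Proj}\ov R$. Since $\ov R_k\supset R_k$, the map $\Phi_{V_1}:X\to\ov X$ is everywhere defined and injective. Together with Lemma \ref{bezout}, this gives $\dim\ov X=n$. An injective holomorphic map between normal spaces of the same pure dimension is an open embedding \cite{GR84}. The image is also the image of the morphism $\Phi_{V_1}\circ\iota$ on $Y'_V$, so it is constructible. Being open in the classical topology, it is Zariski open.
\end{proof}

We give $Z$ the algebraic structure of Proposition \ref{embed}. The restriction of $\Phi_{V_1}$ to the chart $Z_\sigma$ is regular and injective, hence birational onto its image. So for $s_1\in V_1$ and $t\in\cA_{jp_1}$, the holomorphic function $t/s_1^j$ on $Z_{s_1}$ is rational, hence regular. As at the end of the proof of Proposition \ref{affine}, we deduce that
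\begin{equation}\label{alg}
Z_s\text{ is Zariski open and $t/s$ is regular on it, for all $s,t\in\cA_p$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{sub} and of Theorem \ref{main}\,{\rm(iii)}]
Suppose that $\cS_{p_2}$ has no common zero on $Z$, and let $p=p_1+p_2$. By \eqref{ideal}, $\cS_p$ contains $V_1\cdot\cS_{p_2}$. By \eqref{alg}, $\cS_p|_Z$ defines a morphism on $Z$. Its composition with a linear projection is the Segre product of $\Phi_{V_1}$ with a morphism, which is a locally closed embedding. Hence $\cS_p|_Z$ defines a locally closed embedding. For $p$ large, this space is spanned by the series $\theta_{p,\xi}$, by Lemma \ref{span}\,(b). The bound on the degree is \eqref{mass} with $k=d$.

It remains to find the weights $p_2$. By Lemma \ref{jets}, Theorem \ref{finite} and \eqref{ideal}, there is a multiple $q$ of $p_1$ such that $\cS_q$ has no common zero on $Z$. Every positive multiple of $q$ can then serve as $p_2$.

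If $\Gamma$ acts freely, Lemma \ref{jets} shows that neither $\bigcup_a\cS_{2^a}$ nor $\bigcup_b\cS_{3^b}$ has a common zero. By Theorem \ref{finite}, some $\cS_{2^a}$ and some $\cS_{3^b}$ have no common zero on $Z$. Taking products, we see that every large integer can serve as $p_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(i)} and {\rm(ii)}]
By Lemma \ref{jets}, some sections in $\cS_{p'}(E^*)$ form a basis at a point with trivial stabilizer. Contraction with them maps $\cA_p(E)$ injectively to a finite sum of copies of $\cA_{p+p'}$. So $\cA_p(E)$ is finite-dimensional by Lemma \ref{bezout}. As $X$ has finite volume, $\cA_p(E)\subset H^0_{(2)}(X,L^p\otimes E)$. The span of the series $\theta_{p,\xi}$ lies in the first space, and it is dense in the second by Theorem \ref{ilmm}. The three spaces therefore coincide, which proves (i).

By \eqref{theta2}, $\theta_{p,\xi}$ depends only on the average of $\xi$ over $\Gamma_y$, that is, on its orthogonal projection to $(L^p\otimes E)_y^{\Gamma_y}$. This gives one implication in (ii). For the other, set
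\[
r_p(y):=\dim\{s(y):s\in\cS_p(E)\}\,.
\]
By Lemma \ref{span}\,(a), it suffices to show that for all large $p$,
\begin{equation}\label{rank}
r_p(y)=\dim\,(L^p\otimes E)_y^{\Gamma_y}\qquad\text{for all }y\in\wi X\,.
\end{equation}

Choose $q$ such that $\cS_q$ has no common zero. Then $\Gamma_y$ acts trivially on $L^q_y$ for all $y$, so the right-hand side of \eqref{rank} depends only on $p$ modulo $q$. We have $r_{p+q}\geq r_p$ by \eqref{ideal}. By Lemma \ref{jets}, for each fixed $y$ the equality in \eqref{rank} holds for $p$ large.

The subset $\{r_p\geq k\}$ of $X$ is the union of the non-vanishing sets of the sections $s_1\wedge\dots\wedge s_k\in\cA_{kp}(\Lambda^kE)$, with $s_i\in\cS_p(E)$. By Lemma \ref{dom}, it is a union of sets $X_\sigma$, so it is Zariski open by \eqref{alg}. For each $k\leq\operatorname{rk}E$ and each residue class of $p$ modulo $q$, these sets increase with $p$, so they are stationary. Hence $r_{p+q}=r_p$ on all of $X$ for $p$ large, and \eqref{rank} follows.
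\end{proof}

\section{Main applications and examples}\label{s6}

\begin{proof}[Proof of Corollary \ref{hodge}]
As its class is integral, $\om_M$ is the first Chern form of a holomorphic Hermitian line bundle $L_M$. Consider the K\"ahler--Ricci flow
\[
\partial_t\om_t=c_1(K_M,h_t)\,,\qquad\om_0=\om_M\,,
\]
where $h_t$ is the metric induced by $\om_t$. By Shi's theorems \cite{Shi89,Shi97}, it has a solution for small $t>0$, which is K\"ahler, is uniformly equivalent to $\om_M$, and has curvature bounded together with all its covariant derivatives.

On the universal covering, the unit balls of $\om_M$ have volume bounded below, and so do those of $\om_t$. By \cite{CGT82}, $\om_t$ has positive injectivity radius there. For a large integer $k$, the form
\[
k\,\om_{1/k}=k\,\om_M+k\int_0^{1/k}c_1(K_M,h_t)\,dt
\]
is the first Chern form of $L_M^k\otimes K_M$, where $K_M$ carries the geometric mean of the metrics $h_t$. It is parallel for $\om_{1/k}$. So Theorem \ref{main} applies to the universal covering with this metric and this line bundle.
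\end{proof}

\begin{proposition}\label{group}
If $X$ has finite volume, then $\Gamma$ is finitely generated. If in addition $\wi X$ is simply connected, then $\Gamma$ is finitely presented.
\end{proposition}

\begin{proof}
Let $X_\sigma$ be a smooth affine chart as in Proposition \ref{affine}. The manifold $\pi^{-1}(X_\sigma)$ is connected, so $\Gamma$ is the quotient of the finitely presented group $\pi_1(X_\sigma)$ by $\pi_1(\pi^{-1}(X_\sigma))$. If $\wi X$ is simply connected, this subgroup is normally generated by one meridian for each irreducible component of $\{\sigma=0\}\subset\wi X$. By \eqref{alg}, these components form finitely many $\Gamma$-orbits.
\end{proof}

\begin{example}
Let $\wi X$ be a bounded domain whose Bergman metric has bounded geometry, and let $L=K_{\wi X}$, with the metric defined by the Bergman kernel. By \cite[Proposition 1 and Theorem 2]{Yeu09}, this covers bounded homogeneous domains and Teichm\"uller spaces. Let $\Gamma$ be any torsion-free discrete group of automorphisms. By Theorem \ref{sub}, every irreducible closed analytic subset of $\wi X/\Gamma$ of finite Bergman volume is quasi-projective.
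\end{example}

\begin{example}
Let $\wi X$ be a homogeneous K\"ahler manifold whose K\"ahler form is the first Chern form of $L$. Bounded geometry is automatic, so Theorem \ref{main} applies to every lattice whose action lifts to $L$. This includes the Siegel--Jacobi spaces, whose quotients contain abelian varieties and so carry no metric of negative Ricci curvature.

For the symmetric domains of \cite[\S\,6]{ILMM}, part (ii) shows that the threshold for the non-vanishing of the series centred at a point can be chosen independently of that point, apart from the vanishing forced by its stabilizer. For arithmetic groups, this can also be derived from \cite{BB66}.
\end{example}

\begin{example}
The threshold $p_0$ in Theorem \ref{main} must depend on the action of $\Gamma$. Let $\wi X=\C$, and let $L$ be the trivial bundle with metric $e^{-\varphi(\operatorname{Im}z)}$, where $\varphi'=\arctan$. In the coordinates $z=x+\sqrt{-1}\sinh t$, the K\"ahler metric is a constant multiple of $dt^2+dx^2/\cosh^2t$, which has bounded geometry.

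Let $\Gamma$ be generated by $z\mapsto z+\delta$ with $\delta>0$, acting on the fibres of $L$ by $e^{2\pi\sqrt{-1}\alpha}$ with $\alpha$ irrational. The quotient is $\C^*$ and has finite area. The Fourier modes $e^{\sqrt{-1}\lambda z}$ of a section in $\cA_p$ satisfy $\lambda\delta\in2\pi(p\alpha+\Z)$ by invariance, and $|\lambda|\leq p\pi/4$ by boundedness. So $\cA_p=0$ whenever $\dist(p\alpha,\Z)>p\delta/8$. For $\delta$ small enough, all Poincar\'e series up to any prescribed weight vanish identically.
\end{example}

\end{document}
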